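\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\renewcommand{\labelenumi}{(\theenumi)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
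\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}

\title{Generalized Jacquet modules for arbitrary unipotent subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We determine the graded pieces of the support filtration on the generalized Jacquet module of a parabolic induction, for any unipotent subgroup of a real reductive group and any character of it.
They are given by derived twisting functors.
As an application, the generalized Whittaker functor of every real nilpotent orbit is exact on Casselman--Wallach representations.
\end{abstract}

\section{Introduction}
Casselman's Jacquet module~\cite{Cas} consists, in its dual form, of the functionals on a representation which are killed by a power of the nilradical $\fn_0$ of a minimal parabolic subalgebra.
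For a parabolic induction these functionals are distributions on a flag manifold, and sorting them by support gives the Bruhat filtration~\cite{CHM}.
Abe~\cite{Abe} allowed a twist by a character of $\fn_0$, decided which graded pieces are nonzero, and expressed them by twisting functors.
His proof uses the finiteness of the set of $N_0$-orbits and the analytic continuation of intertwining and Jacquet integrals.

We extend Abe's theorem from $N_0$ to every unipotent subgroup.
This covers the groups and characters which define Bessel, Fourier--Jacobi and generalized Whittaker models.
In this generality the orbits come in continuous families, along which the stabilizers and their characters vary.
In place of analytic continuation we prove a vanishing theorem for derived functors.

Here are the statements.
Let $G$ be a real reductive group, $U\subset G$ a unipotent subgroup and $\eta$ a character of $U$ (see Notation below).
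Let $\Ker\eta$ be the kernel of the homomorphism $\cU(\fu)\to\C$ defined by $\eta$.

\begin{defn}
For a $\fu$-module $M$, put
\begin{align*}
\Gamma_{U,\eta}(M)&=\{m\in M\mid (\Ker\eta)^km=0\text{ for some }k\},\\
\Wh_{U,\eta}(M)&=\{m\in M\mid (\Ker\eta)m=0\}.
\end{align*}
The \emph{generalized Jacquet module} of a Casselman--Wallach representation $V$ of $G$ is the $\fg$-module $J'_{U,\eta}(V)=\Gamma_{U,\eta}(V')$.
\end{defn}

The right derived functors $R^d\Gamma_{U,\eta}$ take $\fg$-modules to $\fg$-modules.
They will serve as twisting functors.
Those of Arkhipov~\cite{Ark} and Abe are the special case where $U=N_0\cap w\overline{N_0}w^{-1}$ and $d=\dim U$ (Lemma~\ref{lem:Arkhipov}).

Let $P=LN$ be a parabolic subgroup, $\sigma$ a Casselman--Wallach representation of $L$ and $I(\sigma)=\Ind_P^G\sigma$ the unnormalized smooth induction.
Take any chain
\[
\emptyset=Z_0\subset Z_1\subset\dots\subset Z_r=G/P
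\]
of closed $U$-stable semialgebraic sets, and put
\[
S_i=Z_i\setminus Z_{i-1},\qquad I_i=\{\xi\in J'_{U,\eta}(I(\sigma))\mid\supp\xi\subset Z_i\}.
\]
For a locally closed semialgebraic set $S$, let $\cT(S)$ be the $\fg$-module of tempered distributions which are defined near $S$ and supported on $S$.
A \emph{slice} of $S$ is a subset $Y$ giving a decomposition $S\simeq\R^d\times Y$ whose fibers $\R^d\times\{y\}$ are $U$-orbits.
Both notions are made precise in \S\ref{sec:Bruhat}.

For $x=gP$, put $P_x=gPg^{-1}$, $N_x=gNg^{-1}$ and $U_x=U\cap P_x$.
Let $\sigma_x$ be the representation $p\mapsto\sigma(g^{-1}pg)$ of $P_x$, and put
\[
J_x=\Gamma_{U_x,\eta}(\sigma_x').
\]
This $\fp_x$-module is zero unless $\eta$ is trivial on $U\cap N_x$.
In that case it is the generalized Jacquet module of $\sigma_x$ for the image of $U_x$ in $P_x/N_x$.

\begin{thm}[Corollary~\ref{cor:exact}, Theorems~\ref{thm:nonzero}, \ref{thm:slice} and \ref{thm:orbit}]\label{thm:main}
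If $\eta$ is not unitary, then $J'_{U,\eta}(I(\sigma))=0$.
If $\eta$ is unitary, the following hold.
\begin{enumerate}
\item Restriction of distributions gives $I_i/I_{i-1}\simeq\Gamma_{U,\eta}(\cT(S_i))$.
\item We have $I_i/I_{i-1}\ne0$ if and only if $J_x\ne0$ for some $x\in S_i$.
\item If $S_i$ has a slice $Y$ and its orbits have dimension $d$, then
\[
I_i/I_{i-1}\simeq R^d\Gamma_{U,\eta}(\cT(Y))
\]
as $\fg$-modules.
Every chain has a refinement in which all $S_i$ have slices.
\item If $S_i=Ux$ is a single orbit of dimension $d$, then
\[
I_i/I_{i-1}\simeq R^d\Gamma_{U,\eta}\bigl(\cU(\fg)\otimes_{\cU(\fp_x)}J_x\bigr).
\]
If $\fu=\fc\oplus\fu_x$ for a unipotent subgroup $C\subset U$, then $R^d\Gamma_{U,\eta}$ may be replaced here by $R^d\Gamma_{C,\eta}$.
\end{enumerate}
\end{thm}

For $U=N_0$ and the Bruhat cells, (2) and (4) give the main theorem of \cite{Abe} (Remark~\ref{rem:Abe}).
If $U$ is any normal subgroup of $N_0$, for instance the unipotent radical of a standard parabolic subgroup, then (3) applies to the Bruhat cells without refinement (Remark~\ref{rem:cells}).

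The vanishing theorem behind Theorem~\ref{thm:main} also gives the following.

\begin{thm}[Corollary~\ref{cor:exact}]\label{thm:main2}
Let $\eta$ be unitary.
For every Casselman--Wallach representation $V$ of $G$ we have $R^k\Gamma_{U,\eta}(V')=0$ for $k>0$.
The functor $J'_{U,\eta}$ is exact, and for all $k$
\[
H^k(\fu,J'_{U,\eta}(V)\otimes\C_{-\eta})\simeq H^k(\fu,V'\otimes\C_{-\eta}).
\]
\end{thm}

Our application concerns Whittaker vectors.
A real nilpotent orbit $\cO$ determines a pair $(U,\eta)$, recalled in \S\ref{sec:Wh}.
The generalized Whittaker quotient $V_\cO$ is the maximal Hausdorff quotient of $H_0(\fu,V\otimes\C_\eta)$.

\begin{thm}[Corollary~\ref{cor:heredity}, Theorem~\ref{thm:Wh}]\label{thm:main3}
\leavevmode
\begin{enumerate}
\item For any $U$ and any unitary $\eta$, we have $\Wh_{U,\eta}(I(\sigma)')\ne0$ if and only if $\Wh_{U_x,\eta}(\sigma_x')\ne0$ for some $x\in G/P$.
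\item Let $(U,\eta)$ be attached to a nilpotent orbit $\cO$.
For every Casselman--Wallach representation $V$, the space $H_0(\fu,V\otimes\C_\eta)$ is Hausdorff and $H_k(\fu,V\otimes\C_\eta)=0$ for $k>0$.
The functor $V\mapsto V_\cO$ is exact.
\end{enumerate}
\end{thm}

Gourevitch and Sahi~\cite[\S1]{GS} conjectured that $V\mapsto V_\cO$ is exact, at least on the admissible representations whose Whittaker orbits lie in $\overline\cO$.
Part (2) proves this on the whole Casselman--Wallach category.
We do not treat non-admissible representations, nor the algebraic variant $J^*_\eta$ of \cite{Abe}.

Apart from \cite{Abe}, the closest earlier results concern the case where $U$ is the unipotent radical of a parabolic subgroup $Q$ and $\eta$ is trivial.
There Chan, Wu, Yu and Zhang~\cite{CWYZ} proved that the smooth Casselman--Jacquet functor is exact.
In their proof of Casselman's comparison conjecture, Xiao and Yu~\cite{XY} obtained this case of Theorem~\ref{thm:main2}, and also Theorem~\ref{thm:main}~(1) for the $Q$-orbits and a principal series.
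For nontrivial characters, Theorem~\ref{thm:main3}~(2) for principal orbits goes back to \cite{CHM}.
Exactness results for other special orbits, groups or subcategories are in \cite{WalJ,GGS,WZ}; see also the references in \cite{GS}.
Gourevitch, Sahi and Sayag~\cite{GSS} extend certain equivariant distributions by analytic continuation, and Yom Din~\cite{YD} treats the Bruhat filtration of principal series by $D$-modules.

The outline of our vanishing proof comes from \cite{CHM,LLY,XY}: filter by transversal order, compare polynomial with tempered coefficients, and resolve by principal series.
Here it is carried out for families of orbits, with a character and without a larger group acting transitively.
The other two main steps are a Mayer--Vietoris argument with half-spaces, which produces the twisting functor, and a localization lemma, which gives the pointwise criterion (2).
The model for (2) is the $p$-adic theory of Bernstein and Zelevinsky~\cite{BZ}.
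An archimedean localization principle for actions of reductive groups is in \cite{AG09}.

The paper is arranged as follows.
In \S\ref{sec:Bruhat} we introduce $\cT(S)$ and construct slices.
The derived functors are studied in \S\ref{sec:twist}, and the local computation is done in \S\ref{sec:local}.
Theorem~\ref{thm:main2} is proved in \S\ref{sec:vanish}, the proof of Theorem~\ref{thm:main} is finished in \S\ref{sec:quot}, and Theorem~\ref{thm:main3} is proved in \S\ref{sec:Wh}.
The appendix contains the localization lemma.

\subsection*{Notation}
The group $G$ is a finite central cover of an open subgroup of $\mathbf G(\R)$, where $\mathbf G$ is a connected reductive group over $\R$.
It is a Nash group.
A unipotent subgroup of $G$ is the connected subgroup corresponding to the Lie algebra of a unipotent $\R$-subgroup of $\mathbf G$.
Real Lie algebras are written $\Lie(\cdot)$, their complexifications by German letters, and enveloping algebras by $\cU(\cdot)$.
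A character and its differential have the same name.
We fix a minimal parabolic subgroup $P_0\subset P$ with unipotent radical $N_0$.
A prime on a topological vector space denotes the continuous dual.

A Casselman--Wallach representation is a smooth admissible Fr\'echet representation of moderate growth and finite length.
These representations are nuclear and form an abelian category, in which morphisms have closed image.
Each of them embeds in a representation induced from a finite-dimensional representation of a minimal parabolic subgroup \cite[\S4.2, Ch.~11]{Wal}.
For semialgebraic geometry we refer to \cite{BCR}.
We write $\Gamma$ and $\Wh$ for $\Gamma_{U,\eta}$ and $\Wh_{U,\eta}$.

\section{The Bruhat filtration and slices}\label{sec:Bruhat}
In this section and in \S\ref{sec:local}, $\sigma$ may also be any finite-dimensional representation of $P$.
Put $\cE=G\times_P\sigma$.
Its sections are functions with $f(gp)=\sigma(p)^{-1}f(g)$.
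For a Nash submanifold $S\subset G/P$, let $\cS(S,\cE)$ be the space of Schwartz sections.
A Nash section of $G\to G/P$ over $S$ identifies it with $\cS(S,\sigma)=\cS(S)\widehat\otimes\sigma$.
We use the following standard facts.
See \cite{AG08} and, for Fr\'echet fibers, \cite{CS}; (F2) is the dual of \cite[Propositions~8.2 and 8.3]{CS}.

\begin{itemize}
\item[(F1)] For $\Omega\subset S$ open and semialgebraic, $\cS(\Omega,\cE)$ is the closed subspace of $\cS(S,\cE)$ of sections flat on $S\setminus\Omega$.
Compactly supported sections are dense in it.
Moreover $\cS(\Omega_1\cup\Omega_2,\cE)=\cS(\Omega_1,\cE)+\cS(\Omega_2,\cE)$.
\item[(F2)] Let $S$ be a closed Nash submanifold of an open semialgebraic set $\Omega\subset G/P$, with normal bundle $\mathcal N$.
The elements of $\cS(\Omega,\cE)'$ supported on $S$ have an exhaustive filtration by transversal order, whose graded pieces are naturally $\cS(S,\Sym^k\mathcal N^*\otimes\cE)'$, $k\ge0$.
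\end{itemize}

Let $S$ be a locally closed semialgebraic set.
Choose an open semialgebraic set $\Omega$ in which $S$ is closed, and define a $\fg$-module
\[
\cT(S)=\cT(S,\sigma)=\bigl(\cS(\Omega,\cE)/\cS(\Omega\setminus S,\cE)\bigr)'.
\]
By (F1) it does not depend on $\Omega$, and $I_i=\Gamma\cT(Z_i)$.
For $A\subset S$ closed and semialgebraic, the Hahn--Banach theorem gives an exact sequence of $\fg$-modules
\begin{equation}\label{eq:open-closed}
0\to\cT(A)\to\cT(S)\to\cT(S\setminus A)\to0.
\end{equation}
If $S=A^+\cup A^-$ with $A^\pm$ closed and semialgebraic, then $S\setminus A^-=A^+\setminus A^-$, so \eqref{eq:open-closed} gives
\begin{equation}\label{eq:MV}
0\to\cT(A^+\cap A^-)\to\cT(A^+)\oplus\cT(A^-)\to\cT(S)\to0.
\end{equation}
The functor $\sigma\mapsto\cS(\Omega,\cE)$ is exact, by a partition of unity on $G/P$ and the exactness of $\widehat\otimes$ on nuclear Fr\'echet spaces.
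Hence $\sigma\mapsto\cT(S,\sigma)$ is exact.

We parametrize orbits by jump indices, as in the orbit method (cf.\ \cite[Ch.~3]{CG}).
Fix a basis $e_1,\dots,e_n$ of $\Lie(U)$ such that the spaces $\fu_j=\sum_{k\ge j}\C e_k$ satisfy $[\fu,\fu_j]\subset\fu_{j+1}$.
For $x\in G/P$, put
\[
\Lambda(x)=\{j\mid e_j\notin\fu_x+\fu_{j+1}\}.
\]
This set is constant on orbits because the $\fu_j$ are ideals.
Let $\Lambda=\Lambda(x)$.
For $j\notin\Lambda$ there is a unique $h_j(x)\in\Lie(U_x)$ in $e_j+\sum_{k>j,\,k\in\Lambda}\R e_k$, and these elements form a basis of $\Lie(U_x)$.
Put
\[
c(t)=\exp\sum_{j\in\Lambda}t_je_j\qquad(t\in\R^\Lambda).
\]
By the Campbell--Hausdorff formula, the $i$-th exponential coordinate of $c(t)\exp(\sum_{j\notin\Lambda}t_jh_j(x))$ is $t_i$ plus a polynomial in $t_1,\dots,t_{i-1}$.
Since $U_x$ is connected, $t\mapsto c(t)x$ is therefore a Nash diffeomorphism $\R^\Lambda\to Ux$.

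\begin{defn}
Let $S$ be a locally closed $U$-stable semialgebraic set on which $\Lambda(x)=\Lambda$ is constant.
A semialgebraic subset $Y\subset S$ is a \emph{slice} if
\[
\phi\colon\R^\Lambda\times Y\to S,\qquad\phi(t,y)=c(t)y
\]
is a homeomorphism.
The slice is \emph{regular} if moreover:
\begin{itemize}
\item[(a)] $Y$ and $S$ are Nash submanifolds and $\phi$ is a Nash diffeomorphism;
\item[(b)] there is a Nash map $g\colon Y\to G$ with $y=g(y)P$;
\item[(c)] the normal bundle of $S$ has a Nash frame along $Y$ in which every $U_y$ acts by upper unitriangular matrices;
\item[(d)] each $h_j$ is Nash on $Y$, and $\eta(h_j(y))$ vanishes everywhere or nowhere on $Y$.
\end{itemize}
\end{defn}

\begin{rem}\label{rem:cells}
Any point of an orbit is a regular slice of that orbit.
Now let $U$ be normal in $N_0$.
Choose $e_1,\dots,e_n$ to be the last members of a basis of $\Lie(N_0)$ of the same kind.
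On a Bruhat cell $N_0x$ the jump set for $N_0$ is constant.
It has the form $\Lambda_1\sqcup\Lambda$, where $\Lambda$ is the jump set for $U$.
Define $c_1$ from $\Lambda_1$ as above.
The same triangularity shows that $(t,s)\mapsto c(t)c_1(s)x$ is a diffeomorphism onto $N_0x$.
Hence $c_1(\R^{\Lambda_1})x$ is a slice of the cell.
\end{rem}

\begin{lem}\label{lem:strat}
Let $S\ne\emptyset$ be locally closed, $U$-stable and semialgebraic.
There are finitely many disjoint open $U$-stable semialgebraic subsets $S_\alpha\subset S$, each having a regular slice, such that $\dim(S\setminus\bigcup S_\alpha)<\dim S$.
If $S$ has a slice $Y$, the regular slices can be taken to be $Y\cap S_\alpha$.
\end{lem}
\begin{proof}
By semialgebraic choice there is a semialgebraic set $Y\subset S$ meeting each orbit exactly once.
If a slice is given, we use it.
Partition $Y$ into finitely many Nash submanifolds $Y_\alpha$ on which $\Lambda(y)$ is constant.
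Let $B$ be the set of points of the Zariski closure of $S$ which are nonsingular in dimension $\dim S$.
It is a $U$-stable Nash manifold, open in the Zariski closure, and its complement there has smaller dimension.
Let $S_\alpha$ be the interior of $UY_\alpha\cap B$ in $B$.
These sets are disjoint, open in $S$ and $U$-stable, and they cover $S$ up to a set of smaller dimension.
Discard the empty ones and replace $Y_\alpha$ by $Y_\alpha\cap S_\alpha$.

Now $\phi\colon\R^\Lambda\times Y_\alpha\to S_\alpha$ is a Nash bijection.
It is critical at $(t,y)$ exactly when $T_y(Uy)+T_yY_\alpha\ne T_yS_\alpha$.
By Sard's theorem these $y$ form a closed subset of $Y_\alpha$ of smaller dimension.
Removing their orbits gives (a).
By Engel's theorem and semialgebraic choice, the data in (b) and (c) exist as semialgebraic maps.
These maps and the $h_j$ are Nash outside a closed semialgebraic subset of $Y_\alpha$ of smaller dimension.
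Remove the orbits of this subset and of the boundaries of the zero sets of the functions $\eta(h_j(y))$.
The connected components of what remains satisfy (a)--(d).
\end{proof}

By induction on the dimension, every chain $\{Z_i\}$ has a refinement in which all $S_i$ have regular slices.

\begin{lem}\label{lem:filt}
Assume that $S$ has a regular slice.
Put $\cM=\cS(S,\cE)'$.
For a closed semialgebraic set $A\subset S$, let $\cM_A\subset\cM$ consist of the elements supported on $A$.
Then $\cT(A)$ has an exhaustive filtration $0=F_0\subset F_1\subset\cdots$ by $\fu$-submodules, of positive and possibly infinite length, with $F_k/F_{k-1}\simeq\cM_A$.
\end{lem}
\begin{proof}
Transport the frame in (c) by $c(t)$.
Since $U=c(\R^\Lambda)U_y$, the group $U$ acts on the resulting frame over $S$ by unitriangular matrices.
So $\Sym^k\mathcal N^*$ has a flag of $U$-stable Nash subbundles whose quotients are equivariantly trivial line bundles.
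Together with (F2), this proves the lemma for $A=S$.

The same construction filters $\cT(S\setminus A)$ with graded pieces $\cS(S\setminus A,\cE)'$.
The restriction map in \eqref{eq:open-closed} preserves the filtrations.
On each graded piece it is surjective with kernel $\cM_A$, by (F1).
By the snake lemma, the induced filtration of $\cT(A)$ has graded pieces $\cM_A$.
\end{proof}

\section{Derived functors and twisting functors}\label{sec:twist}
For a $\fu$-module $M$, put $M(-\eta)=M\otimes\C_{-\eta}$ and $H^k_\eta(M)=H^k(\fu,M(-\eta))$.
Thus $H^0_\eta=\Wh$.
Clearly $\Gamma M\ne0$ if and only if $\Wh M\ne0$.
We call $M$
\begin{itemize}
\item \emph{$\eta$-nilpotent} if $\Gamma M=M$;
\item \emph{acyclic} if $R^k\Gamma M=0$ for all $k>0$;
\item \emph{negligible} if $H^k_\eta(M)=0$ for all $k\ge0$.
\end{itemize}
If $M$ is negligible, so is $M\otimes F$ for every finite-dimensional nilpotent $\fu$-module $F$.

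Let $\cP(U)$ be the space of polynomials on $U$, with the action by right translation.
It is a union of finite-dimensional nilpotent submodules.
Let $K_U(M)$ be the Chevalley--Eilenberg complex of $\cP(U)\otimes M(-\eta)$.
Equivalently, it is the complex of polynomial $M$-valued forms on $U$ with differential $d+(\theta-\eta(\theta))\wedge$, where $\theta=u^{-1}du$.
If $M$ is a $\fg$-module, then
\[
(X\omega)(u)=(\Ad(u)^{-1}X)\,\omega(u)\qquad(X\in\fg)
\]
defines an action of $\fg$ commuting with the differential.

\begin{lem}\label{lem:formal}
\leavevmode
\begin{enumerate}
\item We have $R^k\Gamma M=H^k(K_U(M))$, both for $\fu$-modules and for $\fg$-modules.
In particular $R^k\Gamma$ commutes with increasing unions and is zero for $k>\dim U$.
\item An $\eta$-nilpotent module is acyclic.
\item $M$ is negligible if and only if $R^k\Gamma M=0$ for all $k\ge0$.
\item $M$ is acyclic if and only if $M/\Gamma M$ is negligible.
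\end{enumerate}
\end{lem}
\begin{proof}
(1) A $0$-cocycle is determined by its value $m$ at the identity.
We have $m\in\Gamma M$, because a polynomial is killed by a power of $\fu$.
Conversely $m\in\Gamma M$ gives the cocycle $\exp Z\mapsto e^{\eta(Z)-Z}m$.
Hence $H^0(K_U(M))=\Gamma M$.
If $M$ is injective over $\fu$, so is its tensor product with any finite-dimensional module, and thus $H^k(K_U(M))=0$ for $k>0$.
Injective $\fg$-modules are injective over $\fu$ by the Poincar\'e--Birkhoff--Witt theorem.
Since $K_U$ is an exact functor, (1) follows.

(2) The representation $\rho(\exp Z)=e^{Z-\eta(Z)}$ of $U$ on $M$ has polynomial orbit maps.
The substitution $\omega\mapsto\rho\omega$ turns the differential into $d$.
Apply the polynomial Poincar\'e lemma.

(3) If $M$ is negligible, so is $\cP(U)\otimes M$.
Conversely, the polynomial de Rham complex of $U$ is a finite resolution of $\C$ by finite direct sums of copies of $\cP(U)$.
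Tensoring it with $M$ shows that $M$ is negligible if $\cP(U)\otimes M$ is.

(4) By (2), $\Gamma(M/\Gamma M)=0$ and $R^k\Gamma(M/\Gamma M)=R^k\Gamma M$ for $k>0$.
Apply (3).
\end{proof}

Acyclic modules and negligible modules are thus both stable under extensions and increasing unions.

\begin{lem}\label{lem:complement}
Let $C,H\subset U$ be unipotent subgroups with $\fu=\fc\oplus\mathfrak h$, and let $M$ be a $\fg$-module with $\Gamma_{H,\eta}M=M$.
Then $R^k\Gamma_{U,\eta}M\simeq R^k\Gamma_{C,\eta}M$ as $\fg$-modules.
\end{lem}
\begin{proof}
Multiplication $C\times H\to U$ is an isomorphism of varieties, since an open orbit of a unipotent group on an affine variety is also closed.
Restriction of forms $K_U(M)\to K_C(M)$ commutes with $\fg$.
Define a representation $\rho$ of $H$ as in the last proof.
At $u=ch$ we have $\theta_U=\Ad(h)^{-1}\theta_C+\theta_H$.
Hence $\omega\mapsto\rho(h)\omega$ identifies $K_U(M)$ with the tensor product of $K_C(M)$ and the polynomial de Rham complex of $H$.
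So restriction to $h=1$ is a quasi-isomorphism.
\end{proof}

The next lemma rephrases a computation of \cite[\S\S5--6]{Abe}.
Let $C\subset U$ be a unipotent subgroup.
Take a basis $v_1,\dots,v_d$ of $\fc$ such that, for each $j$, the span of $v_1,\dots,v_j$ is a subalgebra having the span of $v_1,\dots,v_{j-1}$ as an ideal.
For $v=v_j$ put
\[
T_vM=\bigl(\cU(\fg)[(v-\eta(v))^{-1}]/\cU(\fg)\bigr)\otimes_{\cU(\fg)}M.
\]
When $C=N_0\cap w\overline{N_0}w^{-1}$, Abe's functor is $T_{w,\eta}M=T_{v_1}\dotsm T_{v_d}(wM)$, where $wM$ is the twist of $M$ by $w$.

\begin{lem}\label{lem:Arkhipov}
We have $R^d\Gamma_{C,\eta}\simeq T_{v_1}\dotsm T_{v_d}$.
\end{lem}
\begin{proof}
Put $a=v-\eta(v)$.
The assignment $a^{-k-1}\otimes m\mapsto\frac{(-s)^k}{k!}\otimes m$ identifies $T_vM$ with the cokernel of $\partial_s+a$ on $\C[s]\otimes M$.
Since $Xa^{-k-1}=\sum_p\binom{k+p}{k}a^{-k-p-1}\ad(v)^pX$, an element $X\in\fg$ acts on this cokernel by $\Ad(\exp sv)^{-1}X$.

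Now put $u=\exp(s_1v_1)\dotsm\exp(s_dv_d)$.
By iteration, $T_{v_1}\dotsm T_{v_d}M$ is the quotient of $\C[s_1,\dots,s_d]\otimes M$ by the images of the operators $\partial_{s_j}+u^{-1}\partial_{s_j}u-\eta(v_j)$, and $X$ acts by $\Ad(u)^{-1}X$.
The $s_j$ are polynomial coordinates on the complexification of $C$, so this quotient is $H^d(K_C(M))$.
\end{proof}

\section{Distributions along a regular slice}\label{sec:local}
In this section $\eta$ is unitary and $S$ has a regular slice $Y$.
We regard a section $f$ over $S$ as the function $(t,y)\mapsto f(c(t)g(y))$.
Then $\cM=\cS(\R^\Lambda\times Y,\sigma)'$.
Put $\partial_j=\partial/\partial t_j$ and $\eta(t)=\sum_{j\in\Lambda}t_j\eta(e_j)$.
Define operators on $\sigma$ by
\[
b_j(y)=d\sigma\bigl(\Ad(g(y))^{-1}h_j(y)\bigr)+\eta(h_j(y))\qquad(j\notin\Lambda).
\]

We compute $H^*_\eta$ in a moving frame of $\fu$.
Let $\cA$ be the ring of polynomials in $t$ whose coefficients are complex-valued Nash functions on $Y$.
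It acts on $\cM$ by multiplication.
Define elements of $\cL=\cA\otimes\fu$ by
\[
\ell_j=(\partial_jc)c^{-1}\quad(j\in\Lambda),\qquad\ell_j=\Ad(c(t))h_j(y)\quad(j\notin\Lambda).
\]
Calculating modulo $\fu_{i+1}$ for each $i$, we find
\begin{equation}\label{eq:tri}
\ell_j=e_j+\sum_{i>j}m_{ji}e_i,\qquad m_{ji}\in\cA\text{ depends only on $y$ and the $t_k$ with $k<i$}.
\end{equation}
So the $\ell_j$ form an $\cA$-basis of $\cL$.
As a vector field on $S$, the element $\ell_j$ is $-\partial_j$ if $j\in\Lambda$, and is zero otherwise.
Inverting \eqref{eq:tri}, we see that $e_i$ acts on functions by
\begin{equation}\label{eq:field}
\sum_{j\in\Lambda,\ j\ge i}a_{ij}\partial_j,\qquad a_{ij}\in\cA\text{ depends only on $y$ and the $t_k$ with $k<j$}.
\end{equation}
Hence $\fu$ preserves $\cA$.
It acts locally nilpotently: if the $t_j$ are given positive weights which increase fast enough with $j$, all the fields \eqref{eq:field} lower the weighted degree.

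The space $\cL$ is a Lie algebra under
\[
[aX,bZ]=ab[X,Z]+a(Xb)Z-b(Za)X\qquad(a,b\in\cA,\ X,Z\in\fu).
\]
It acts on $\cM(-\eta)$ by $(aX)\xi=a(X-\eta(X))\xi$.

\begin{lem}\label{lem:frame}
\leavevmode
\begin{enumerate}
\item If $i\in\Lambda$, then $[\ell_i,\ell_j]=0$ for all $j$.
If $i,j\notin\Lambda$, then $[\ell_i,\ell_j]$ is a combination of the $\ell_k$ with $k\notin\Lambda$ and $k>\max(i,j)$, with coefficients depending only on $y$.
\item On $\cM(-\eta)$, the element $\ell_j$ acts by $-(\partial_j+\eta(e_j))$ if $j\in\Lambda$, and by $\xi\mapsto-\xi\circ b_j$ if $j\notin\Lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $[\,,]_0$ for the pointwise bracket.
For $i,j\in\Lambda$ we have $[\ell_i,\ell_j]=[\ell_i,\ell_j]_0-\partial_i\ell_j+\partial_j\ell_i$, which is zero by the Maurer--Cartan equation.
For $i\in\Lambda$ and $j\notin\Lambda$ we have $\partial_i\ell_j=[\ell_i,\ell_j]_0$, so the bracket is again zero.
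For $i,j\notin\Lambda$ it equals $\Ad(c)[h_i(y),h_j(y)]$.

(2) On test functions, $\ell_j$ acts by $-\partial_j$ in the first case and by $d\sigma(\Ad(g(y))^{-1}h_j(y))$ in the second.
For the untwisted action on $\cM$ we have
\[
\langle\ell_j\xi,f\rangle=-\langle\xi,\ell_jf\rangle-\sum_{i>j}\langle\xi,(e_im_{ji})f\rangle.
\]
The last sum is zero by \eqref{eq:tri} and \eqref{eq:field}.
Finally $\eta$ kills $[\fu,\fu]$, so $\eta(\ell_j)$ is $\eta(e_j)$ in the first case and $\eta(h_j(y))$ in the second.
\end{proof}

By a \emph{half-space} in a set with a slice $Y$ we mean a subset
\[
\phi\bigl(\{t\mid\pm t_j\ge0,\ t_k=0\text{ for }k>j\}\times Y\bigr),\qquad j\in\Lambda.
\]

\begin{prop}\label{prop:local}
\leavevmode
\begin{enumerate}
\item If $A$ is a half-space, then $\cM_A$ is negligible.
\item We have $\Wh\cM=\{e^{-\eta(t)}\otimes\zeta\mid\zeta\in\cS(Y,\sigma)',\ \zeta\circ b_j=0\text{ for all }j\notin\Lambda\}$.
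\item If $U_y$ acts trivially on $\sigma_y$ for all $y\in Y$, then $\cM$ is acyclic.
\end{enumerate}
\end{prop}
\begin{proof}
Let $M\subset\cM$ be stable under $\cA$ and $\fu$.
The complex computing $H^*_\eta(M)$ is $\Hom_\cA(\bigwedge_\cA\cL,M(-\eta))$, with the Chevalley--Eilenberg differential of $\cL$.
We describe cochains by their values on the basis $\{\ell_j\}$.
By Cartan's formula the Lie derivative along $\ell_j$ is homotopic to zero.
So $M$ is negligible as soon as one of these Lie derivatives is bijective.
Note also that multiplication by $e^{\eta(t)}$ is an automorphism of $\cM$, because $\eta$ is unitary.
It conjugates $\partial_j+\eta(e_j)$ to $\partial_j$.

(1) Let $j$ be the index defining $A$, say with sign $+$.
By Lemma~\ref{lem:frame}, the Lie derivative along $\ell_j$ acts on each component of a cochain by $-(\partial_j+\eta(e_j))$.
It suffices to show that $\partial_j$ is bijective on $\cM_A$.
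The elements of $\cM$ supported on $\{t_j\ge0\}$ form the dual of
\[
\bigl(\cS(\R)/\cS(\R_{<0})\bigr)\,\widehat\otimes\,\cS(\R^{\Lambda\setminus\{j\}}\times Y,\sigma).
\]
The first factor is the space of rapidly decreasing smooth functions on $[0,\infty)$.
Differentiation is an automorphism of it, with inverse $f\mapsto-\int_t^\infty f$.
This inverse commutes with multiplication by functions of the other variables.
Hence it respects the support conditions $t_k=0$, and (1) follows.

(2) The sequence $0\to\cS(\R)\xrightarrow{\partial}\cS(\R)\xrightarrow{\int}\C\to0$ is topologically split.
Apply it to one variable at a time.
We find that the Koszul complex of the operators $\partial_j+\eta(e_j)$, $j\in\Lambda$, on $\cM$ has cohomology $e^{-\eta(t)}\otimes\cS(Y,\sigma)'$, concentrated in degree $0$.
Now (2) follows from Lemma~\ref{lem:frame}~(2).

(3) Here $b_j(y)=\eta(h_j(y))$.
Suppose that one of these functions has no zero.
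Then it is a unit of $\cA$.
By Lemma~\ref{lem:frame}, the Lie derivative along $\ell_j$ is $-\eta(h_j(y))$ plus a nilpotent $\cA$-linear operator.
So $\cM$ is negligible.

Otherwise all $b_j$ are zero by (d).
Put
\[
\cM_0=\cA\cdot\Wh\cM=e^{-\eta(t)}\C[t]\otimes\cS(Y,\sigma)'.
\]
This submodule is $\eta$-nilpotent, because $\fu$ is locally nilpotent on $\cA$.
Grade cochains by the numbers of their arguments $\ell_j$ with $j\in\Lambda$ and with $j\notin\Lambda$.
By Lemma~\ref{lem:frame}, this makes the complexes for $\cM_0$ and $\cM$ into bounded double complexes, whose rows are sums of the Koszul complexes in the proof of (2).
By that proof and the polynomial Poincar\'e lemma, $\cM_0\subset\cM$ induces a quasi-isomorphism on each row.
Hence $\cM/\cM_0$ is negligible, and $\cM$ is acyclic by Lemma~\ref{lem:formal}.
\end{proof}

\section{Vanishing of the higher derived functors}\label{sec:vanish}
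Let $V$ be a Casselman--Wallach representation.
For $\xi\in\Wh V'$ and $v\in V$, the function $\xi(u^{-1}v)=\eta(u)\xi(v)$ has polynomial growth on $U$.
So if $\eta$ is not unitary, then $\Wh V'=0$ and hence $J'_{U,\eta}(V)=0$.
From now on $\eta$ is unitary.

\begin{thm}\label{thm:acyclic}
For every locally closed $U$-stable semialgebraic set $S\subset G/P$ and every Casselman--Wallach representation $\sigma$ of $L$, the module $\cT(S,\sigma)$ is acyclic.
\end{thm}
\begin{proof}
First let $P=P_0$ and let $\tau$ be an irreducible finite-dimensional representation of $P_0$.
Then $N_0$ acts trivially on $\tau$.
Every unipotent subgroup of $P_0$ lies in $N_0$, so $U_y$ acts trivially on $\tau_y$ for all $y$.
If $S$ has a regular slice, $\cT(S,\tau)$ is acyclic by Proposition~\ref{prop:local}~(3) and Lemma~\ref{lem:filt}.
For general $S$, use induction on $\dim S$, Lemma~\ref{lem:strat} and \eqref{eq:open-closed}.
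By exactness in $\tau$, the result holds for every finite-dimensional representation $\tau$ of $P_0$.

Now let $P$ be arbitrary.
Choose an exact sequence $0\to\sigma\to\sigma_1\to\sigma_2\to0$ of Casselman--Wallach representations, with $\sigma_1=\Ind_{L\cap P_0}^L\tau$ and $\tau$ finite-dimensional.
Let $q\colon G/P_0\to G/P$ be the projection.
Under induction in stages, a section is flat on a set $Z\subset G/P$ exactly when the corresponding section is flat on $q^{-1}Z$.
So $\cT(S,\sigma_1)=\cT(q^{-1}S,\tau)$, and this module is acyclic.
The exact sequence
\[
0\to\cT(S,\sigma_2)\to\cT(S,\sigma_1)\to\cT(S,\sigma)\to0
\]
gives $R^k\Gamma\cT(S,\sigma)\simeq R^{k+1}\Gamma\cT(S,\sigma_2)$ for $k\ge1$.
Since $R^k\Gamma=0$ for $k>\dim U$, descending induction on $k$, for all $\sigma$ at once, finishes the proof.
\end{proof}

\begin{cor}\label{cor:exact}
The functor $\Gamma$ preserves the exactness of \eqref{eq:open-closed} whenever $A$ and $S$ are $U$-stable.
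In particular $I_i/I_{i-1}\simeq\Gamma\cT(S_i)$.
Moreover, Theorem~\ref{thm:main2} holds.
\end{cor}
\begin{proof}
The first assertion follows from $R^1\Gamma\cT(A)=0$.
Taking $P=G$ in Theorem~\ref{thm:acyclic} shows that $V'$ is acyclic.
As $V\mapsto V'$ is exact, so is $J'_{U,\eta}$.
The comparison of cohomology is Lemma~\ref{lem:formal}~(4).
\end{proof}

\begin{cor}\label{cor:fiber}
For every $x\in G/P$, the module $\sigma_x'/J_x$ is negligible with respect to $(U_x,\eta)$.
\end{cor}
\begin{proof}
The ideal $\mathfrak v=\fu\cap\fn_x$ of $\fu_x$ acts trivially on $\sigma_x$.
Suppose that $\eta(Z)\ne0$ for some $Z\in\mathfrak v$.
The Lie derivative along $Z$ is then $-\eta(Z)$ plus a nilpotent operator.
So $\sigma'_x$ is negligible and $J_x=0$.

Otherwise $\eta$ descends to the image of $U_x$ in $P_x/N_x\simeq L$, which is a unipotent subgroup.
By Theorem~\ref{thm:main2} for $L$, the module $W=\sigma'_x/J_x$ is negligible for $\fu_x/\mathfrak v$.
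The Hochschild--Serre spectral sequence has
\[
E_2^{p,q}=H^p\bigl(\fu_x/\mathfrak v,\,H^q(\mathfrak v,\C)\otimes W(-\eta)\bigr).
\]
These terms vanish, since $H^q(\mathfrak v,\C)$ is a finite-dimensional nilpotent module.
\end{proof}

\section{The successive quotients}\label{sec:quot}
Let $S\subset G/P$ be locally closed, $U$-stable and semialgebraic.
By Corollary~\ref{cor:exact}, the following three theorems complete the proof of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:nonzero}
We have $\Gamma\cT(S)\ne0$ if and only if $J_x\ne0$ for some $x\in S$.
\end{thm}
\begin{proof}
Suppose that $J_x\ne0$.
Then $\Wh_{U_x,\eta}(\sigma'_x)\ne0$.
Apply Proposition~\ref{prop:local}~(2) and Lemma~\ref{lem:filt} to the orbit $Ux$ with slice $\{x\}$.
We get $\Gamma\cT(Ux)\ne0$.
By Corollary~\ref{cor:exact}, this module is a quotient of the submodule $\Gamma\cT(S\cap\overline{Ux})$ of $\Gamma\cT(S)$.

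Suppose that $J_x=0$ for all $x\in S$.
By Lemma~\ref{lem:strat}, \eqref{eq:open-closed} and induction on $\dim S$, we may assume that $S$ has a regular slice $Y$.
By Lemma~\ref{lem:filt} it is enough to prove $\Wh\cM=0$.
Consider the maps
\[
B_y\colon\bigoplus_{j\notin\Lambda}\sigma\to\sigma,\qquad(v_j)\mapsto\sum_jb_j(y)v_j.
\]
Up to sign, the transpose of $B_y$ is the first differential of the complex computing $H^*(\fu_y,\sigma'_y(-\eta))$.
This complex is exact by Corollary~\ref{cor:fiber}.
So the transpose is injective.
Its image is the kernel of the next differential, and is therefore weak-$*$ closed.
By the closed range theorem for Fr\'echet spaces, $B_y$ is surjective for every $y$.

Expanding $\Ad(g(y))^{-1}h_j(y)$ in a basis of $\fp$, we see that $B_y$ is a finite combination of fixed operators with smooth coefficients.
By Lemma~\ref{lem:localization}, applied in small coordinate balls of $Y$, any $\zeta$ as in Proposition~\ref{prop:local}~(2) vanishes on $C_c^\infty(Y)\otimes\sigma$.
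This subspace is dense in $\cS(Y,\sigma)$, so $\Wh\cM=0$.
\end{proof}

\begin{thm}\label{thm:slice}
Assume that $S$ has a slice $Y$, and put $d=\#\Lambda$.
Then $R^d\Gamma\cT(Y)\simeq\Gamma\cT(S)$ as $\fg$-modules, and $R^k\Gamma\cT(Y)=0$ for $k\ne d$.
\end{thm}
\begin{proof}
We claim that $\cT(A)$ is negligible for every half-space $A\subset S$.
If $Y$ is regular, this follows from Proposition~\ref{prop:local}~(1) and Lemma~\ref{lem:filt}.
In general take the sets $S_\alpha$ of Lemma~\ref{lem:strat}, with regular slices $Y\cap S_\alpha$.
Their complement $S^-$ in $S$ has the slice $Y\cap S^-$.
The sets $A\cap S_\alpha$ and $A\cap S^-$ are half-spaces.
So the claim follows from \eqref{eq:open-closed} by induction on $\dim S$.

Write $\Lambda=\{j_1<\dots<j_d\}$.
Let $A_m\subset S$ be defined by $t_{j_{m+1}}=\dots=t_{j_d}=0$.
Then $A_0=Y$ and $A_d=S$.
For $m\ge1$, the set $A_m$ is the union of two half-spaces which meet in $A_{m-1}$.
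By \eqref{eq:MV} and the claim, the connecting homomorphism
\[
R^k\Gamma\cT(A_m)\to R^{k+1}\Gamma\cT(A_{m-1})
\]
is an isomorphism of $\fg$-modules for every integer $k$.
Hence $R^k\Gamma\cT(S)\simeq R^{k+d}\Gamma\cT(Y)$.
Now apply Theorem~\ref{thm:acyclic}.
\end{proof}

\begin{thm}\label{thm:orbit}
Put $d=\dim Ux$ and $M_x=\cU(\fg)\otimes_{\cU(\fp_x)}J_x$.
Then $\Gamma\cT(Ux)\simeq R^d\Gamma_{U,\eta}M_x$.
If $\fu=\fc\oplus\fu_x$ for a unipotent subgroup $C$, this module is also isomorphic to $R^d\Gamma_{C,\eta}M_x$.
\end{thm}
\begin{proof}
By (F2) and the Poincar\'e--Birkhoff--Witt theorem, $\cT(\{x\})=\cU(\fg)\otimes_{\cU(\fp_x)}\sigma'_x$.
The subspace $J_x$ is $\fp_x$-stable, since $\fu_x$ acts nilpotently on $\fp_x$.
Put $W=\sigma'_x/J_x$.
By Theorem~\ref{thm:slice}, the first assertion follows once we know that $\cT(\{x\})/M_x=\cU(\fg)\otimes_{\cU(\fp_x)}W$ is negligible.

Filter this module by the images of $\cU(\fu)\,\cU_k(\fg)\otimes W$, where $\cU_k(\fg)$ is the standard filtration.
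The graded pieces are the $\fu$-modules
\[
\cU(\fu)\otimes_{\cU(\fu_x)}\bigl(\Sym^k(\fg/(\fu+\fp_x))\otimes W\bigr).
\]
The module in parentheses is negligible for $\fu_x$ by Corollary~\ref{cor:fiber}.
By Poincar\'e duality, negligibility is equivalent to the vanishing of all twisted homology.
So the graded pieces are negligible by Shapiro's lemma.

Finally $M_x$ is generated by $J_x$, so $\Gamma_{U_x,\eta}M_x=M_x$.
The second assertion follows from Lemma~\ref{lem:complement}.
\end{proof}

\begin{rem}\label{rem:Abe}
Let $U=N_0$ and $x=wP$, where $w$ has minimal length in its coset modulo the little Weyl group of $L$.
We may take $C=N_0\cap w\overline{N_0}w^{-1}$.
If $\eta$ is trivial on $N_0\cap wNw^{-1}$, then $J_x$ is the twist by $w$ of $J=J'_{N_0\cap L,\,w^{-1}\eta}(\sigma)$.
By Lemma~\ref{lem:Arkhipov} the graded piece is $T_{w,\eta}(\cU(\fg)\otimes_{\cU(\fp)}J)$, as in \cite[Theorem~1.2]{Abe}.
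\end{rem}

\section{Whittaker vectors}\label{sec:Wh}
Theorem~\ref{thm:nonzero} for $S=G/P$ gives the following criterion, with no condition on the parameters of $\sigma$.

\begin{cor}\label{cor:heredity}
We have $\Wh_{U,\eta}(I(\sigma)')\ne0$ if and only if $\Wh_{U_x,\eta}(\sigma'_x)\ne0$ for some $x\in G/P$.
\end{cor}

Let $\cO\subset\Lie(G)$ be a nilpotent orbit.
If $\cO=0$, take $U$ trivial.
Otherwise take an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $f\in\cO$.
Let $\Lie(G)_j$ be the $j$-eigenspace of $\ad h$, and let $\varphi$ be the Killing pairing with $f$.
Choose a Lagrangian subspace $\mathfrak y\subset\Lie(G)_1$ for the form $\varphi([\cdot,\cdot])$.
The pair attached to $\cO$ is given by
\[
\Lie(U)=\mathfrak y\oplus\bigoplus_{j\ge2}\Lie(G)_j,\qquad\eta=2\pi\sqrt{-1}\,\varphi|_{\fu}.
\]
The maximal Hausdorff quotient of $H_0(\fu,V\otimes\C_\eta)$ is the generalized Whittaker quotient $V_\cO$ of \cite[\S2]{GS}.
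We use the following theorem of Skryabin~\cite{Skr} (see also \cite[\S6]{GG}):
\emph{for this pair, every $\eta$-nilpotent $\fg$-module $M$ satisfies $H^k_\eta(M)=0$ for $k>0$.}

\begin{thm}\label{thm:Wh}
Let $(U,\eta)$ be attached to $\cO$.
\begin{enumerate}
\item For every locally closed $U$-stable semialgebraic set $S\subset G/P$ and every $k>0$, we have $H^k_\eta(\cT(S))=0$.
In particular $\Wh I_i/\Wh I_{i-1}\simeq\Wh\cT(S_i)$.
\item For every Casselman--Wallach representation $V$ of $G$, we have $H_0(\fu,V\otimes\C_\eta)=V_\cO$ and $H_k(\fu,V\otimes\C_\eta)=0$ for $k>0$.
The functor $V\mapsto V_\cO$ is exact.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By Theorem~\ref{thm:acyclic} and Lemma~\ref{lem:formal}~(4), $H^k_\eta(\cT(S))=H^k_\eta(\Gamma\cT(S))$.
As $\Gamma\cT(S)$ is an $\eta$-nilpotent $\fg$-module, this is zero for $k>0$ by Skryabin's theorem.
The second assertion follows from \eqref{eq:open-closed}.

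(2) The homology is computed by the complex of Fr\'echet spaces $\bigwedge\fu\otimes V\otimes\C_\eta$.
Its continuous dual computes $H^*_\eta(V')$, which vanishes in positive degrees by (1) with $P=G$.
So the image of each dual differential is the kernel of the next one, and is weak-$*$ closed.
By the closed range theorem, all differentials of the original complex have closed image.
Hence $H_k(\fu,V\otimes\C_\eta)$ is a Fr\'echet space with dual $H^k_\eta(V')$.
It is therefore zero for $k>0$, and it equals $V_\cO$ for $k=0$.
Exactness follows from the long exact sequence of homology.
\end{proof}

\appendix
\section{A localization lemma for vector-valued distributions}
Surjectivity is not an open condition for maps of Fr\'echet spaces.
We get around this by the Baire category theorem.

\begin{lem}\label{lem:localization}
Let $Y\subset\R^m$ be open and let $E,F$ be Fr\'echet spaces.
Take finitely many continuous linear maps $B_a\colon F\to E$ and functions $\beta_a\in C^\infty(Y)$.
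Assume that $B_y=\sum_a\beta_a(y)B_a$ is surjective for every $y\in Y$.
Let $\zeta$ be a bilinear form on $C_c^\infty(Y)\times E$ such that
\[
|\zeta(\psi,v)|\le\|\psi\|_{C^r}\,p_0(v),\qquad\sum_a\zeta(\beta_a\psi,B_aw)=0
\]
for all $\psi$, $v\in E$ and $w\in F$, where $r\ge0$ is an integer and $p_0$ is a continuous seminorm.
Then $\zeta=0$.
\end{lem}
\begin{proof}
Suppose that the support $\Sigma\subset Y$ of $\zeta$ is not empty.
Put $s=r+m+1$.
Fix a countable set of continuous seminorms on $E$ such that every continuous seminorm is dominated by one of them.
By the open mapping theorem, for each $y$ we can successively choose $p_1,\dots,p_s$ in this set so that
\begin{equation}\label{eq:chain}
\inf\Bigl\{\sum_ap_k(B_aw)\Bigm|B_yw=v\Bigr\}\le p_{k+1}(v)\qquad(v\in E,\ 0\le k<s).
\end{equation}
There are only countably many such sequences.
By the Baire category theorem we can fix one sequence, and an open ball $O$ relatively compact in $Y$ and meeting $\Sigma$, such that the set $\Sigma_1$ of $y\in\Sigma\cap O$ satisfying \eqref{eq:chain} is dense in $\Sigma\cap O$.

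Let $|\psi|_k$ be the least constant with $|\zeta(\psi,v)|\le|\psi|_k\,p_k(v)$ for all $v$.
Let $y\in\Sigma_1$.
By assumption,
\[
\zeta(\psi,B_yw)=\sum_a\zeta\bigl((\beta_a(y)-\beta_a)\psi,B_aw\bigr).
\]
So \eqref{eq:chain} gives $|\psi|_{k+1}\le\max_a|(\beta_a(y)-\beta_a)\psi|_k$.
By iteration,
\begin{equation}\label{eq:iterate}
|\psi|_s\le\max_{a_1,\dots,a_s}\Bigl\|\psi\prod_{i=1}^s(\beta_{a_i}(y)-\beta_{a_i})\Bigr\|_{C^r}.
\end{equation}

Fix $\psi\in C_c^\infty(O)$.
Using a lattice partition of unity of mesh $\varepsilon$, write it as a sum of at most $C\varepsilon^{-m}$ functions $\psi_\mu\in C_c^\infty(O)$.
Each has support of diameter at most $C\varepsilon$, and derivatives of order $k\le r$ bounded by $C\varepsilon^{-k}$.
Here and below the constants do not depend on $\varepsilon$ or $\mu$.
If $\supp\psi_\mu$ misses $\Sigma$, then $|\psi_\mu|_s=0$.
Otherwise some $y\in\Sigma_1$ lies within $\varepsilon$ of $\supp\psi_\mu$, and \eqref{eq:iterate} gives $|\psi_\mu|_s\le C\varepsilon^{s-r}$.
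Hence $|\psi|_s\le C\varepsilon^{s-r-m}=C\varepsilon$.
Letting $\varepsilon\to0$, we see that $\zeta$ vanishes on $O$.
This contradicts $\Sigma\cap O\ne\emptyset$.
\end{proof}

\end{document}
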